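\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\db}{\bar{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Uniform estimates on non-smooth strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform estimates for $\db$ on arbitrary finite intersections of strictly pseudoconvex domains, without transversality and with critical points of the defining functions allowed. Smoothness of the defining function, in contrast, can be given up only in part. On strictly pseudoconvex domains with $C^{1,\alpha}$ boundary, uniform estimates for $(0,1)$-forms hold for every $\alpha>0$ in $\C^2$. In $\C^n$, $n\ge3$, they hold for $\alpha\ge 1-2/(n+1)$ and can fail for $\alpha<1-2/n$.
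\end{abstract}

\maketitle

\section{Introduction}

Range and Siu in \cite{RS} carried the uniform estimates of Grauert and Lieb \cite{GL} and of Henkin \cite{He70} over to domains with corners.

\begin{thrm}[Range-Siu]
Let $D\subset\subset\C^n$ be a transversal intersection of finitely many smooth strictly pseudoconvex domains, and let $0<\kappa<1/2$. For every smooth, bounded, $\db$-closed $(0,q)$-form $f$ on $D$, $q\ge1$, there is a solution of $\db u=f$ with $\|u\|_{C^\kappa}\lesssim\|f\|_\infty$.
\end{thrm}

Transversality is used twice. The solution is a sum of integrals over the edges of $D$, and the defining functions are among the coordinates in which these integrals are estimated. Whether such a hypothesis is needed is an old problem, studied for pseudoconvex polyhedra by Sergeev and Henkin \cite{SH}. Henkin and Leiterer \cite{HL} obtained uniform estimates for one defining function with critical points, and Peters \cite{Pe89} for two smooth domains in arbitrary position. For more domains, the results of \cite{Pe91} assume weak transversality and lose derivatives (see the account in \cite{Go}). To our knowledge the existence of bounded solutions has remained open for three or more domains.

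We show that no condition on the differentials is needed. Call a bounded open set $D\subset\C^n$ a \emph{Henkin-Leiterer intersection} if each point of $\partial D$ has a neighborhood $U$ and finitely many strictly plurisubharmonic functions $r_j\in C^2(U)$ with
\[
D\cap U=\{z\in U: r_1(z)<0,\dots,r_N(z)<0\}.
\]
Such a set may have cusps and infinitely many components. Let $Z^p_q(D)$ be the space of $\db$-closed $(0,q)$-forms in $L^p(D)$. Let $\Lambda_p$ be the space of forms on $\C^n$ with finite norm
\[
\|u\|_p+\sup_{h\neq0}|h|^{-1/2}\|u(\cdot+h)-u\|_p .
\]
Thus $\Lambda_\infty=C^{1/2}(\C^n)$.

\begin{thrm}\label{main}
Let $D$ be a Henkin-Leiterer intersection, $1\le q\le n$ and $1\le p\le\infty$. There is a bounded linear operator $T:Z^p_q(D)\to\Lambda_p$ with $\db Tf=f$ on $D$. In particular, for $p=\infty$,
\[
\|Tf\|_{C^{1/2}}\lesssim\|f\|_{L^\infty(D)}.
\]
\end{thrm}

For $n\ge2$ the exponent cannot be improved even on the ball \cite{Ke}. Strict plurisubharmonicity is essential: Proposition \ref{poly} gives a degenerate analytic polyhedron without uniform estimates.

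The proof starts from Ehsani's treatment \cite{Eh} of one defining function with critical points. He works on an exhaustion with constants independent of the exhaustion parameter, and bounds the support function from below by $|\langle\partial r(z),\zeta-z\rangle|+|\zeta-z|^2$. He then keeps track of the factors $\gamma=|\partial r|$ in the numerators, which compensate for the degeneration of this linear form. We do the same with all the minors $\gamma_J=|\bigwedge_{j\in J}\partial r_j|$. Corners produce logarithmic losses, which we cancel by an integration by parts. The use of $\db f=0$ for such a purpose goes back to Henkin \cite{He71}. Here the direction of integration has to be chosen at each scale according to the ratios of the $\gamma_J$.

The other hypothesis of the classical theory is that the defining functions have two derivatives. Gong and Lanzani \cite{GoL} reach $C^{1,1}$ boundaries under a convexity assumption and for differentiable data, while the $L^2$ theory extends to Lipschitz boundaries \cite{Sh}. For $1<s<2$ write $C^s=C^{1,s-1}$. A bounded domain is \emph{strictly pseudoconvex of class} $C^s$ if $D=\{r<0\}$, where $r$ is $C^s$ near $\overline D$, $dr\ne0$ on $\partial D$, and $r-|z|^2$ is plurisubharmonic. Put
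\[
\kappa^+=\frac12-(n-1)\Big(\frac1s-\frac12\Big),\qquad
\kappa^-=\begin{cases}\kappa^+, & n=2,\\ \kappa^+-\frac{2-s}4, & n\ge3.\end{cases}
\]

\begin{thrm}\label{rough}
Let $n\ge2$ and $1<s<2$.
\begin{enumerate}
\item[i)] If $0<\kappa<\kappa^-$ and $D$ is strictly pseudoconvex of class $C^s$, then for every $f\in Z^\infty_1(D)$ there is a solution of $\db u=f$ with $\|u\|_{C^\kappa(\overline D)}\lesssim\|f\|_\infty$.
\item[ii)] If $0\le\kappa<1$ and $\kappa>\kappa^+$, there are such a domain and a closed $(0,1)$-form, continuous on $\overline D$, with no solution in $C^\kappa(\overline D)$. For $\kappa=0$ there is no bounded solution.
\end{enumerate}
\end{thrm}

In $\C^2$, therefore, uniform estimates hold for all $s>1$, and the critical H\"older exponent is $1-1/s$. For $n\ge3$ they hold when $s\ge2-2/(n+1)$ and can fail when $s<2-2/n$. In particular they fail on some strictly pseudoconvex Lipschitz domains. The earlier counterexamples \cite{Si,Be93,FS,Du} are weakly pseudoconvex. We do not determine the exact threshold for $n\ge3$, nor do we decide the Lipschitz case in $\C^2$.

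\section{Admissible forms}

Let $B$ be a ball of diameter at most $1/2$ with center $a$, and let $r_1,\dots,r_N$ be strictly plurisubharmonic and $C^2$ near $\overline B$. We write $\partial_k=\partial/\partial\zeta_k$. Let $\iota$ be contraction with $\sum(\zeta_k-z_k)\partial_k$. Following Andersson \cite{An} we use the antiderivation
\[
\cD=\iota-\db,\qquad \cD^2=0.
\]
Define
\begin{gather*}
S_j=\sum_k\Big(\partial_kr_j(\zeta)-\frac12\sum_l\partial_k\partial_lr_j(a)(\zeta_l-z_l)\Big)d\zeta_k,\\
F_j=\iota S_j,\qquad \phi_j=F_j-r_j(\zeta).
\end{gather*}
These are $C^1$ in $\zeta$ and holomorphic in $z$. If $B$ is small, Taylor's formula gives $c>0$ with
\begin{equation}\label{taylor}
2\operatorname{Re}\phi_j(\zeta,z)\ge-r_j(\zeta)-r_j(z)+c|\zeta-z|^2\quad\text{on }B\times B.
\end{equation}
We call $\Omega=\{\zeta\in B:r_j(\zeta)<0\text{ for all }j\}$ a \emph{model set} if (\ref{taylor}) holds and $\Omega\subset\subset B$. If $D$ is a Henkin-Leiterer intersection, each $a\in\overline D$ is the center of a ball $B_a$ for which $D\cap B_a$ is a model set. Indeed, we may add $|\zeta-a|^2-\epsilon^2$ to the list of defining functions.

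Fix a model set $\Omega$. We use the weight $G=g_1\wedge\dots\wedge g_N$, where
\begin{equation}\label{weight}
g_j=\Big(1-\cD\frac{S_j}{\phi_j}\Big)^{n+2}
=\Big(\frac{-r_j}{\phi_j}+\frac{\db S_j}{\phi_j}+\frac{S_j\wedge\db\phi_j}{\phi_j^2}\Big)^{n+2}.
\end{equation}
Both $g_j$ and the data $f$ are extended by zero to $\zeta\notin\Omega$. For $0<t\le1$ and a small constant $c_0<1/8$, let $\Omega_t$ and $\Omega_t'$ be the open neighborhoods of $\Omega$ of radii $c_0t^2$ and $2c_0t^2$. We take $c_0$ so small that $\Omega_1'\subset B$. Given $z,z_0\in\Omega'_t$ with $|z-z_0|\le2nt$, we set
\begin{equation}\label{scale}
\zeta=z+t\xi,\qquad \xi\in V=\{1/4<|\xi|<4\},\qquad
\ell_j(\xi)=\frac1t\sum_k\partial_kr_j(z_0)\xi_k .
\end{equation}
The first lemma corresponds to Lemma 2.1 of \cite{Eh}.

\begin{lemma}\label{phi}
If $c_0$ is small, then for $\xi\in V$ and $\zeta\in\Omega$,
\[
|\phi_j|\gtrsim|r_j(\zeta)|+t^2(1+|\ell_j(\xi)|).
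\]
\end{lemma}

\begin{proof}
Since $r_j(z)\le Cc_0t^2$, (\ref{taylor}) gives $|\phi_j|\gtrsim|r_j(\zeta)|+t^2$. Hence $|F_j|\lesssim|\phi_j|$. Finally, $F_j=t^2\ell_j(\xi)+O(t^2)$.
\end{proof}

\begin{defn}
Let $\ell$ be a complex linear function on $\C^n$. A form of even degree on $V$ is \emph{admissible} for $\ell$ if it can be written as
\[
b_0+(1+|\ell|)^{-2}\big(d\ell\wedge b_1+d\bar\ell\wedge b_2+d\ell\wedge d\bar\ell\wedge b_3\big)
\]
with measurable forms $|b_i|\le C$. We call $C$ its constant.
\end{defn}

No bound on $|d\ell|$ is assumed. Since $d\ell\wedge d\ell=0$, a product of two forms admissible for $\ell$ is admissible, with a constant depending only on theirs and on $n$.

\begin{lemma}\label{adm}
In the coordinates (\ref{scale}), $g_j$ is admissible for $\ell_j$, with a constant independent of $t$, $z$ and $z_0$.
\end{lemma}

\begin{proof}
As forms in $\xi$,
\[
S_j=t^2(d\ell_j+O(1)),\qquad \db S_j=O(t^2),\qquad \db\phi_j=-t^2(d\bar\ell_j+O(1)).
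\]
By Lemma \ref{phi} the last bracket in (\ref{weight}) is admissible, and so is its power.
\end{proof}

Now let $\ell_1,\dots,\ell_N$ be any complex linear functions. For $J\subset\{1,\dots,N\}$ and a multi-index $\nu\in\mathbb N_0^N$ put
\begin{gather*}
d\ell_J=\bigwedge_{j\in J}d\ell_j,\qquad \gamma_J=|d\ell_J|,\qquad
\nu(J)=\sum_{j\in J}\nu_j,\qquad a_J=2^{-\nu(J)}\gamma_J,\\
E_\nu=\{\xi\in V:|\ell_j(\xi)|\le2^{\nu_j+1}\text{ for all }j\},
\end{gather*}
with $\gamma_\emptyset=1$.

\begin{lemma}\label{vol}
If $\gamma_I\gamma_J\neq0$, then $|E_\nu|\,a_Ia_J\le C_n\min(a_I/a_J,\,a_J/a_I)$.
\end{lemma}

\begin{proof}
On the orthogonal complement of its kernel, the map $(\ell_j)_{j\in J}$ has real Jacobian comparable to $\gamma_J^2$. Hence $|E_\nu|\lesssim4^{\nu(J)}\gamma_J^{-2}=a_J^{-2}$. The same holds for $I$.
\end{proof}

\section{Local integral representation}

With $\db$ acting in both variables, define
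\[
\beta=\frac{\partial_\zeta|\zeta-z|^2}{|\zeta-z|^2},\qquad
\cB=\sum_{k=1}^n\beta\wedge(\db\beta)^{k-1},\qquad
Kf(z)=\frac1{(2\pi i)^n}\int_\Omega\cB\wedge G\wedge f .
\]
An integral always refers to the component of top degree in the variable of integration. Off the diagonal, $\cD\cB=1$.

We use the weighted Koppelman formula \cite{BA,An}. Suppose $G$ is any smooth sum of $(k,k)$-forms in $\zeta$ which is holomorphic in $z$, satisfies $\cD G=0$, and has scalar part $1$ for $\zeta=z$. Then
\begin{equation}\label{kop}
h=\db Kh+K\db h
\end{equation}
for smooth, compactly supported $(0,q)$-forms $h$, $q\ge1$.

\begin{thrm}\label{rep}
Let $G$ be given by (\ref{weight}), and let $f\in Z_q^1(\Omega)$, $q\ge1$.
\begin{enumerate}
\item[i)] $\db Kf=f$ on $\Omega$.
\item[ii)] For $z\in\Omega'_t$, $\cD(G\wedge f)=0$ as a current on the whole shell $t/4<|\zeta-z|<4t$.
\end{enumerate}
\end{thrm}

\begin{proof}
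Mollifying $S_j/\phi_j$ in $\zeta$ gives smooth weights on relatively compact subsets, which converge locally uniformly to $G$. After mollifying $h$ as well, we obtain (\ref{kop}) for our $G$ whenever $h$ has compact support in $\Omega$ and $h,\db h\in L^1$. For such $h$ the same approximation gives $\cD(G\wedge h)=-G\wedge\db h$ on the shell.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. We exhaust $\Omega$ by means of $\chi^\epsilon=\prod_j\chi(r_j/\epsilon)$ and take $h=\chi^\epsilon f$. Each nonzero term in the expansion of $g_j$ contains $r_j^2$, for reasons of degree. Hence $|G||\db\chi^\epsilon|=O(\epsilon)$ wherever the $|\phi_j|$ are bounded below. By (\ref{taylor}) this is so for $z$ in a compact subset of $\Omega$, and by Lemma \ref{phi} it is so on the shell. Both assertions follow as $\epsilon\to0$.
\end{proof}

\section{Cancellation between scales}

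An estimate of $G$ by its absolute value loses powers of $\log(1/t)$. The next theorem removes them, uniformly in the position of the $\ell_j$. In it $\iota$ is contraction with $\sum\xi_k\partial/\partial\xi_k$, in agreement with (\ref{scale}).

\begin{thrm}\label{cancel}
For any complex linear functions $\ell_1,\dots,\ell_N$ there is a function $\Phi\ge0$ on $V$, with $\int\Phi\le C(n,N)$, which has the following property. Let $g_j$ be admissible for $\ell_j$, let $G=g_1\wedge\dots\wedge g_N$, and let $f$ be an integrable form with $\cD(G\wedge f)=0$ on $V$. Then for all smooth forms $A$ with compact support in $V$,
\[
\Big|\int A\wedge G\wedge f\Big|\lesssim\|A\|_{C^1}\int\Phi|f|.
\]
The implied constant depends only on $n$, $N$ and the constants of the $g_j$.
\end{thrm}

\begin{proof}
Let $\vartheta_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\vartheta(x)=\vartheta_0(x)-\vartheta_0(2x)$. Put $\theta_{j,0}=\vartheta_0(|\ell_j|)$ and $\theta_{j,m}=\vartheta(2^{-m}|\ell_j|)$ for $m\ge1$. The smooth forms
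\[
w_{j,m}=\theta_{j,m}-\db\theta_{j,m}\wedge\frac{d\ell_j}{\ell_j}
\]
are uniformly admissible for $\ell_j$, are supported where $1+|\ell_j|\approx2^m$, and satisfy $\sum_mw_{j,m}=1$. Moreover
\[
w_{j,m}=\cD v_{j,m},\qquad v_{j,m}=\theta_{j,m}\frac{d\ell_j}{\ell_j},\qquad m\ge1 .
\]
So all the $w_{j,m}$, including $w_{j,0}$, are $\cD$-closed. Our integral is the finite sum of the terms
\[
X_\nu=\int\bigwedge_iw_{i,\nu_i}\wedge A\wedge G\wedge f .
\]
We bound each by $\|A\|_{C^1}\int\Phi_\nu|f|$, up to a constant. For $\nu=0$ we can take $\Phi_0=1_{E_0}\sum_{I,J}\gamma_I\gamma_J$, and $\int\Phi_0\lesssim1$ by Lemma \ref{vol}.

Let $\nu\neq0$, and let $j$ be any index with $\nu_j\ge1$. A compactly supported $\cD$-exact current has integral zero, by Stokes' theorem and because the image of $\iota$ has no component of top degree. Therefore
\[
X_\nu=\int v_{j,\nu_j}\wedge\bigwedge_{i\neq j}w_{i,\nu_i}\wedge\cD A\wedge G\wedge f .
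\]
We have $|\cD A|\lesssim\|A\|_{C^1}$ and
\begin{align*}
v_{j,\nu_j}\wedge g_j&=2^{-\nu_j}d\ell_j\wedge O(1)+8^{-\nu_j}d\ell_j\wedge d\bar\ell_j\wedge O(1),\\
w_{i,\nu_i}\wedge g_i&=O(1)+4^{-\nu_i}\big(d\ell_i\wedge O(1)+d\bar\ell_i\wedge O(1)+d\ell_i\wedge d\bar\ell_i\wedge O(1)\big).
\end{align*}
Multiply out, and sort the terms by their explicit factor $d\ell_I\wedge d\bar\ell_J$. Always $j\in I$. With $I'=I\setminus\{j\}$, and $\triangle$ denoting symmetric difference, we see that we can take
\[
\Phi_\nu=1_{E_\nu}\sum_{I\ni j}\sum_Ja_Ia_J\,2^{-\nu(I'\triangle J)}.
\]
For $\gamma_I\gamma_J\ne0$ put $c_{IJ}=\log_2(\gamma_I/\gamma_J)$. Then
\[
|\log_2(a_I/a_J)|=|c_{IJ}-\nu_j-\nu(I')+\nu(J)|\ge|c_{IJ}-\nu_j|-\nu(I'\triangle J).
\]
Let $\Sigma$ be the set of all the $c_{IJ}$. It has at most $4^N$ elements and contains $0$. Lemma \ref{vol} now gives
\[
\int\Phi_\nu\lesssim2^{-\dist(\nu_j,\Sigma)}.
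\]

We choose $j$ so that $\dist(\nu_j,\Sigma)$ is largest. As $0\in\Sigma$, this can be done with $\nu_j\geq1$. The function $\Phi=\sum\Phi_\nu$ then depends only on the $\ell_j$, and
\[
\int\Phi\lesssim\sum_\nu2^{-\max_j\dist(\nu_j,\Sigma)}
\le\Big(\sum_{m\ge0}2^{-\dist(m,\Sigma)/N}\Big)^N\le C(n,N).\qedhere
\]
\end{proof}

\section{Estimates}

\begin{prop}\label{local}
Theorem \ref{main} holds for a model set $\Omega$.
\end{prop}

\begin{proof}
Let $t$ run through $1,1/2,1/4,\dots$. For $z\in\Omega_t'$ and $|y-z|<t/8$ put
\[
U_t(z,y)=\frac1{(2\pi i)^n}\int_\Omega\vartheta(|\zeta-y|/t)\,\cB(\zeta,y)\wedge G(\zeta,z)\wedge f(\zeta).
\]
This is a smooth $(0,q-1)$-form in $y$, and it is holomorphic in $z$. With $u_t(y)=U_t(y,y)$ we have $Kf=\sum u_t$ on $\Omega$.

Divide $\C^n$ into cubes $Q$ of side $t$. In each one which meets $\Omega'_t$ choose $z_0\in Q\cap\Omega_t'$. Let $\Phi_Q$ be the function which Theorem \ref{cancel} assigns to the $\ell_j$ of (\ref{scale}), and set
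\[
M_tf(z)=\int_V\Phi_Q(\xi)|f(z+t\xi)|\,dV(\xi),\qquad z\in Q\cap\Omega_t'.
\]
By Minkowski's inequality, $\|M_tf\|_{L^p(Q\cap\Omega'_t)}\lesssim\|f\|_{L^p(9Q)}$. Hence $\|M_tf\|_{L^p(\Omega_t')}\lesssim\|f\|_p$.

In $\beta\wedge(\db\beta)^{k-1}$ the coefficient of $d\bar y_L$, $|L|=q-1$, is a form of degree $2k-q$ in $\zeta$, whose coefficients are homogeneous of degree $1-2k$ in $\zeta-y$. After multiplication by $\vartheta$ and the substitution (\ref{scale}), it becomes $t^{1-q}A$. Here $A$ has compact support in $V$, and $A$ and $t\nabla_yA$ are bounded in $C^1(V)$. The form $f$ acquires the factor $t^q$. Lemma \ref{adm} and Theorem \ref{rep} ii) allow us to apply Theorem \ref{cancel}, which gives
\[
|U_t(z,y)|+t|\nabla_yU_t(z,y)|\lesssim t\,M_tf(z).
\]
For $y\in\Omega_t$, Cauchy's estimate bounds $\nabla_zU_t$ at $(y,y)$ by $Ct^{-2}$ times the mean of $|U_t(\cdot,y)|$ over the ball with center $y$ and radius $c_0t^2$. Thus
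\[
\|u_t\|_{L^p(\Omega_t)}\lesssim t\|f\|_p,\qquad\|\nabla u_t\|_{L^p(\Omega_t)}\lesssim t^{-1}\|f\|_p .
\]
Take cutoffs $\eta_t\in C_c^\infty(\Omega_t)$, equal to $1$ on $\Omega$, with $|\nabla\eta_t|\lesssim t^{-2}$. The forms $\eta_tu_t$ satisfy the same bounds on $\C^n$. Hence $Tf=\sum\eta_tu_t$ converges in $L^p$, and
\[
\|Tf(\cdot+h)-Tf\|_p\lesssim\sum_t\min(t,|h|/t)\|f\|_p\lesssim|h|^{1/2}\|f\|_p.
\]
By Theorem \ref{rep} i), $\db Tf=f$ on $\Omega$.
\end{proof}

To pass to $D$ we use the action of the coordinate functions on cohomology, in the manner of Laufer \cite{La}.

\begin{proof}[Proof of Theorem \ref{main}]
Write $Z_q=Z_q^p(D)$, and let $Y_q$ consist of those $f\in Z_q$ which have a solution in $\Lambda_p$. Let $T_a$ be the operator of Proposition \ref{local} for $D\cap B_a$. Take a finite partition of unity $\psi_a\in C_c^\infty(B_a)$ near $\overline D$, and put $T_0=\sum\psi_aT_a$. On $D$,
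\[
\db T_0f=f-Rf,\qquad Rf=-\sum\db\psi_a\wedge T_af .
\]
The operator $R:Z_q\to Z_q$ is compact, by the Riesz-Kolmogorov theorem or, for $p=\infty$, by Arzel\`a-Ascoli. So $Z_q/Y_q$ is finite dimensional.

We prove $Y_q=Z_q$ by descending induction, the case $q>n$ being trivial. Multiplications by the coordinates act on $Z_q/Y_q$ and commute. If this space is not zero, there are $a\in\C^n$ and a linear functional $\lambda\neq0$ on $Z_q$ which vanishes on $Y_q$ and on each $(\zeta_k-a_k)Z_q$. Choose $f$ with $\lambda(f)\ne0$. We may assume that $f$ vanishes near $a$: if $a\in\overline D$, subtract $\db(\psi T_af)\in Y_q$, where $\psi\in C_c^\infty(B_a)$ equals $1$ near $a$.

Fix $z=a$ in $\iota$ and $\cB$. Then $v=\cB\wedge f$ is in $L^p(D)$, $\cD v=f$, and $v=v_1+\dots+v_m$, with $v_k$ of bidegree $(k,q+k-1)$. Comparison of bidegrees gives $\db v_m=0$. If $m\ge2$, the induction hypothesis yields $w\in L^p$ with $\db w=v_m$. Replacing $v$ by $v+\cD w$ lowers $m$. We thus reach $m=1$, so that $\db v_1=0$ and $f=\iota v_1$. This says $f\in\sum(\zeta_k-a_k)Z_q$, a contradiction.

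Finally, $I-R$ is Fredholm, so $(I-R)R'=I-R''$ with $R'$ bounded and $R''$ bounded and of finite rank. Choose solutions $T'f\in\Lambda_p$ linearly for $f$ in the range of $R''$. Then $T=T_0R'+T'R''$ has the required properties.
\end{proof}

\section{Boundaries below $C^{1,1}$}

Here we prove Theorem \ref{rough} i). We may assume $|f|\le1$. Shrink the domain of $r$ and fix $\delta_0<1/2$ so that $\{r<2\delta_0\}$ is relatively compact in it and $|dr|\gtrsim1$ where $|r|\le2\delta_0$.

Let $r_\epsilon$ be the standard mollification of $r$, plus $\epsilon$. The smooth domains $\{r_\epsilon<0\}\subset\subset D$ exhaust $D$. The $r_\epsilon$ are bounded in $C^s$, and $r_\epsilon-|z|^2$ is plurisubharmonic. We mollify $f$ too. By Arzel\`a-Ascoli it suffices to treat smooth $r$ and $f\in C^\infty(\overline D)$, provided the constants are independent of $\epsilon$. We drop the index $\epsilon$, and use no upper bound on $r$ beyond its $C^s$ norm.

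Put $\delta_k=2^{-k}\delta_0$ and $D_k=\{r<\delta_k\}$. These sets are pseudoconvex. Consider a point $z$ and an integer $m\geq1$ with
\begin{equation}\label{depth}
\delta_m\le-r(z)\le2\delta_m .
\end{equation}
Take unitary coordinates centered at $z$ in which $\partial r(z)$ is a positive multiple of $d\zeta_n$. Let
\[
P_k=\{|\zeta_i|<c\delta_k^{1/s}\ (i<n),\quad|\zeta_n|<c\delta_k\},
\]
with $c$ so small that $|r-r(z)|\le\delta_k/2$ on $P_k$. Let $\rho_k\in C_c^\infty(P_k)$ be the product of $n$ rescalings of a fixed nonnegative radial function on the unit disc, each with integral $1$.

\begin{lemma}\label{HL}
Let $0<\kappa<1/2$ and $\db u=f$ on $D$. Suppose $\int_{\{r<-\delta_0/2\}}|u|\lesssim1$ and
\begin{equation}\label{goal}
\Big|\int u\,\nabla\rho_m\Big|\lesssim\delta_m^{\kappa-1}
\end{equation}
whenever (\ref{depth}) holds. Then $\|u\|_{C^\kappa(\overline D)}\lesssim1$.
\end{lemma}

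\begin{proof}
Let $\Gamma$ be the Newtonian fundamental solution of $\sum\partial_k\db_k$. For a compactly supported $(0,1)$-current $g$ put $\bB g=\sum\partial_k\Gamma*g_k$. The function $\bB(1_Df)$ is bounded in $C^\theta$ for each $\theta<1$, and $h=u-\bB(1_Df)$ is harmonic in $D$. With $\delta=\delta_m$ and $\theta$ near $1$,
\begin{equation}\label{pot}
\Big|\int\bB(1_Df)\nabla\rho_m\Big|\lesssim\delta^{\theta/s-1}\le\delta^{-1/2}.
\end{equation}
The form $\db h=f-\db\bB(1_Df)$ has harmonic coefficients. On $P_m$ it therefore equals its convolution with a radial mollifier of radius $\approx\delta$, whence $|\nabla\db h|\lesssim\delta^{\theta-2}$ there. The Cauchy-Pompeiu formula in each variable gives
\[
\Big|\nabla h(z)-\int\rho_m\nabla h\Big|\lesssim\delta^{1/s+\theta-2}\le\delta^{-1/2}.
\]
So $|\nabla h|\lesssim|r|^{\kappa-1}$ where $r\ge-\delta_0$. On the rest of $D$, $h$ and $\nabla h$ are bounded by the $L^1$ hypothesis. The Hardy-Littlewood lemma completes the proof.
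\end{proof}

In $\C^2$ we extend $f$ across the boundary by duality. We use Kato's inequality, which Berndtsson \cite{Be92} applied to weighted estimates in one variable.

\begin{proof}[Proof of Theorem \ref{rough} i) for $n=2$]
Let $d^c=i(\db-\partial)$. On $D^+=\{0<r<\delta_0\}$ consider the positive form
\[
\Theta=r\,dd^cr+2\,dr\wedge d^cr .
\]
For real $\eta\in C_c^\infty(D_0)$ put $J=\int_{D^+}d\eta\wedge d^cr\wedge dd^cr$. Since $r$ and the pullback of $dr$ vanish on $\partial D$, Stokes' theorem gives
\[
\int_{D^+}r\,dd^c\eta\wedge dd^cr=-J,\qquad\int_{D^+}dd^c\eta\wedge dr\wedge d^cr=J.
\]
Applying it once more,
\[
\int_{D^+}dd^c\eta\wedge\Theta=J=-\int_{\partial D}\eta\,d^cr\wedge dd^cr-\int_{D^+}\eta\,(dd^cr)^2 .
\]
For complex $\psi\in C_c^\infty(D_0)$ take $\eta=(|\psi|^2+\varepsilon^2)^{1/2}-\varepsilon$. This is a convex function of $\psi$ with gradient at most $1$, so $dd^c\eta\wedge\Theta\ge-|dd^c\psi\wedge\Theta|$. On $\partial D$ the form $d^cr\wedge dd^cr$ dominates a fixed multiple of surface measure $d\sigma$. Letting $\varepsilon\to0$,
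\[
\int_{\partial D}|\psi|\,d\sigma\lesssim\int_{D^+}|dd^c\psi\wedge\Theta|.
\]
The current $\db(1_Df\wedge d\zeta_1\wedge d\zeta_2)$ is a measure bounded by $C\,d\sigma$. By the Hahn-Banach theorem it equals $\db\partial(b\Theta)$ on $D_0$, where $|b|\lesssim1$ and $b=0$ off $D^+$. Define $\tilde f$ by
\[
\tilde f\wedge d\zeta_1\wedge d\zeta_2=1_Df\wedge d\zeta_1\wedge d\zeta_2-\partial(b\Theta).
\]
This current has compact support, is closed on $D_0$, and equals $f$ on $D$.

Subtracting from $r$ its affine Taylor polynomial and integrating against a cutoff, we find
\begin{equation}\label{mass}
\int_{D^+\cap B(x,R)}\Delta r\lesssim R^{2+s}.
\end{equation}
In particular $b\Theta$ has bounded mass. The coefficients of $\db\bB\tilde f-\tilde f$ are $\sum_k\partial_k\Gamma*(\db_j\tilde f_k-\db_k\tilde f_j)$. This form is therefore smooth and closed on $D_0$, with uniformly bounded derivatives on $D_1$. By H\"ormander's theorem and interior regularity it equals $\db u'$ on $D_1$, with $\|u'\|_{C^1(\overline D)}\lesssim1$. Then $u=\bB\tilde f-u'$ solves $\db u=f$ on $D$ and is uniformly bounded on $\{r<-\delta_0/2\}$.

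By (\ref{pot}) it remains to verify (\ref{goal}) for $h=\bB(\tilde f-1_Df)$. In the coordinates attached to $z$,
\begin{gather*}
h=\sum_k\big(\partial_1\partial_k\Gamma*\mu_{2k}-\partial_2\partial_k\Gamma*\mu_{1k}\big),\\
\mu_{jk}=c'b\,\big(r\,\partial_j\db_kr+2\,\partial_jr\,\db_kr\big),
\end{gather*}
where $|c'|$ is an absolute constant. We estimate $\int\rho_m\nabla h$. Let $\delta=\delta_m$. For $x\in P_m$ and $\zeta\in D^+$ we have $|\zeta-x|\gtrsim\delta+r(\zeta)$, and $|\nabla^l\Gamma(x-\zeta)|\lesssim|\zeta-x|^{-2-l}$. There are three kinds of terms.

\emph{Case a).} The terms with $r\,\partial_j\db_kr$. By (\ref{mass}) they contribute at most a multiple of
\[
\sup_x\int_{D^+}\frac{\Delta r}{|\zeta-x|^4}\lesssim\delta^{s-2}\le\delta^{-1/s}.
\]

\emph{Case b).} The terms with $\partial_1r$. Since $\partial_1r(z)=0$, we have $|\partial_1r(\zeta)|\lesssim|\zeta-x|^{s-1}+\delta^{1-1/s}$. Integration against $|\zeta-x|^{-5}$ gives $O(\delta^{s-2}+\delta^{-1/s})$.

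\emph{Case c).} The terms with $\partial_2r$. Their kernel carries a derivative $\partial_1$, which we move onto $\rho_m$. Since $\int|\partial_1\rho_m|\lesssim\delta^{-1/s}$ and the remaining kernel is $O(|\zeta-x|^{-4})$, they contribute $O(\delta^{-1/s}\log(1/\delta))$.

So (\ref{goal}) holds for every $\kappa<1-1/s=\kappa^-$.
\end{proof}

In higher dimensions we localize the $L^2$ estimates instead. On $D_k$ put
\begin{gather*}
X_k=2-r/\delta_k\geq1,\qquad\varphi_k=-X_k-\log X_k,\qquad\omega_k=i\partial\db\varphi_k,\\
H_k=X_k^2+\frac{|\zeta-z|^2}{\delta_k}+\frac{|\ell|^2}{\delta_k^s},\qquad
W_k=H_k^{-n-2}e^{-M\varphi_k},
\end{gather*}
where $\ell=\sum\partial_jr(z)(\zeta_j-z_j)$ and $M$ is a large constant. Only $H_k$ and $W_k$ depend on $z$.

We use the H\"ormander-Demailly theorem \cite{De} in the following form. On a bounded pseudoconvex open set let $\varphi$ be smooth and bounded, with $i\partial\db\varphi\ge\lambda\omega>0$. Let $g=\sum\sigma_j\wedge h_j$ be $\db$-closed, where the $\sigma_j$ are $(0,1)$-forms with $|\sigma_j|_\omega\le1$. Then the minimal solution of $\db v=g$ in $L^2(e^{-\varphi})$, with Euclidean pointwise norms, satisfies $\|v\|\le\lambda^{-1/2}\sum\|h_j\|$. This follows from the usual statement, since the curvature operator $A$ of $\varphi$ satisfies $\langle A^{-1}(\sigma\wedge h),\sigma\wedge h\rangle\le|\sigma|^2_{i\partial\db\varphi}|h|^2$ by the Schwarz inequality. The next lemma uses the device of Berndtsson and Charpentier \cite{BC}.

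\begin{lemma}\label{agmon}
Let $M$ be large. On $D_k$ or on $D_{k+1}$, let $g=\sum\sigma_j\wedge h_j$ be closed, with $|\sigma_j|_{\omega_k}\le1$ and $h_j\in L^2$. The minimal solution $v$ in $L^2(e^{-M\varphi_k})$ satisfies, for every $z$ as in (\ref{depth}),
\[
\|v\|_{L^2(W_k)}\le\sum\|h_j\|_{L^2(W_k)} .
\]
Moreover,
\begin{equation}\label{layer}
\int_{\{-\delta_k\le r\le0\}}W_k\lesssim\delta_k^{n+s/2}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $k$. From $\omega\ge i\partial\db r/\delta+i\partial X\wedge\db X/X^2$ we get $|d\zeta_j|_\omega\le\delta^{1/2}$ and $|\partial X|_\omega\le X$. Writing $d\ell=\partial r+O(|\zeta-z|^{s-1})$, we obtain
\[
\delta^{-s/2}|d\ell|_\omega\lesssim X+(\delta^{-1/2}|\zeta-z|)^{s-1}\lesssim H^{1/2}.
\]
Also $i\partial\db X\le0$. So $w=(n+2)\log H$ satisfies $|\db w|_\omega\le C$ and $i\partial\db w\le C\omega$, with $C$ independent of $M$.

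The form $e^{-w}v$ is orthogonal to the closed forms in $L^2(e^{w-M\varphi})$. In that space it is thus the minimal solution for the datum $e^{-w}(g-\db w\wedge v)$. Since $i\partial\db(M\varphi-w)\ge(M-C)\omega$,
\[
\|v\|_{L^2(W)}\le(M-C)^{-1/2}\Big(\sum\|h_j\|_{L^2(W)}+C\|v\|_{L^2(W)}\Big).
\]
For large $M$ the last term can be absorbed.

For (\ref{layer}) it suffices to show that $\{|r|\le\delta,\ H\le R^2\}$ has volume $O(R^{2n+2}\delta^{n+s/2})$ for $R\ge1$. This is trivial if $R\delta^{1/2}$ exceeds a small constant. Otherwise $\partial r/\partial\operatorname{Re}\zeta_n\gtrsim1$ on the ball $|\zeta-z|\le R\delta^{1/2}$, so each line in the direction of $\operatorname{Re}\zeta_n$ meets the set in length $O(\delta)$. The other coordinates satisfy $|\operatorname{Im}\zeta_n|\lesssim R\delta^{s/2}$ and $|\zeta_j|\le R\delta^{1/2}$ for $j<n$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough} i) for $n\ge3$]
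We prove the estimate with $\kappa=\kappa^->0$. Let $\chi_k=\chi(r/\delta_k)$, with $\chi$ as in the proof of Theorem \ref{rep}. Then $|\db\chi_k|_{\omega_k}\lesssim1$. Let $v_k$ be the minimal solution of $\db v_k=\db\chi_k\wedge f$ in $L^2(D_k,e^{-M\varphi_k})$. The form
\[
f_k=\chi_kf-v_k
\]
is closed on $D_k$. Let $u_0$ be the minimal solution of $\db u_0=f_0$ in $L^2(D_0)$. For $k\ge1$ let $u_k$ be the minimal solution in $L^2(D_k,e^{-M\varphi_{k-1}})$ of
\[
\db u_k=f_k-f_{k-1}=(\chi_k-\chi_{k-1})f-v_k+v_{k-1}.
\]
None of these depends on $z$. The H\"ormander-Demailly estimate gives $\|v_k\|_{L^2(D)}\lesssim\delta_k^{1/2}$ and $\|u_k\|_{L^2(D)}\lesssim\delta_k$. So $u=\sum u_k$ is bounded in $L^2(D)$ and solves $\db u=f$.

On $D_k$ we have $X_{k-1}=1+X_k/2$, and hence $W_{k-1}\lesssim W_k$. We apply Lemma \ref{agmon} twice, the second time with $\sigma_j=\delta_{k-1}^{-1/2}d\bar\zeta_j$:
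\[
\int_{D_k}|v_k|^2W_k\lesssim\delta_k^{n+s/2},\qquad
\int_{D_k}|u_k|^2W_{k-1}\lesssim\delta_k^{n+1+s/2}.
\]
The polydisc $P_{\min(k,m)}$ lies in $D_k$. On it $H_k\lesssim X_k^2$, so that $W_k,W_{k-1}\gtrsim1$. Its volume is at least $|P_k|\approx\delta_k^{2+2(n-1)/s}$, and
\[
n+1+\frac s2-2-\frac{2(n-1)}s=2\kappa .
\]
Thus the mean of $|u_k|$ over $P_{\min(k,m)}$ is $O(\delta_k^\kappa)$. For $k\le m$, the mean of $|f_k|$ over $P_k$ is $O(\delta_k^{\kappa-1/2})$.

A radial test function on a disc with integral zero has its Cauchy transform supported in that disc. Changing one factor of $\rho_k$ at a time, we can therefore write
\[
\rho_k-\rho_{k-1}=\sum_j\db_j\psi_j,\qquad\psi_j\in C_c^\infty(P_{k-1}),\qquad
|\nabla\psi_j|\lesssim\delta_k^{1/s-1}/|P_k| .
\]
Let $U_k=u_0+\dots+u_k$, so that $\db U_k=f_k$ on $D_k$. For $1\le k\le m$, integration by parts gives
\[
\Big|\int U_{k-1}\nabla(\rho_k-\rho_{k-1})\Big|\lesssim\delta_k^{1/s-1}\delta_k^{\kappa-1/2}\le\delta_k^{\kappa-1}.
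\]
Consequently
\begin{align*}
\int u\nabla\rho_m&=\sum_{k\le m}\int u_k\nabla\rho_k+\sum_{k=1}^m\int U_{k-1}\nabla(\rho_k-\rho_{k-1})+\sum_{k>m}\int u_k\nabla\rho_m\\
&=O\Big(\sum_{k\le m}\delta_k^{\kappa-1}+\delta_m^{-1}\sum_{k>m}\delta_k^\kappa\Big)=O(\delta_m^{\kappa-1}),
\end{align*}
and Lemma \ref{HL} applies.
\end{proof}

\section{Counterexamples}

As in \cite{Si,Be93,FS}, we use a Hartogs domain to turn a uniform estimate into weighted estimates on the base. The weights have truncated logarithmic poles on a complete intersection, where the values of a holomorphic function nearly satisfy the Euler-Jacobi relation.

\begin{proof}[Proof of Theorem \ref{rough} ii)]
Let $m=n-1$, with coordinates $(z,w)\in\C^m\times\C$. Since $\kappa>\kappa^+$, we can choose $0<a<m$ and $\eta>0$ so that
\[
b=\frac1s-\frac12-2\eta>0,\qquad\kappa+ab>\frac12+\eta .
\]
Then choose an integer $d\ge3$ with $\eta\,(m(d-1)-ad)\ge1$. Put $P(x)=(x_1^d-1,\dots,x_m^d-1)$. For a large integer $\tau$ let $t=\tau^{-1/2-\eta}$, $\varepsilon=\tau^{-b}$, and
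\[
\lambda_\tau(z)=\frac a\tau\log\frac{|P(z/t)|^2+\varepsilon^2}{m+\varepsilon^2}.
\]
This function is smooth and plurisubharmonic, and it is $O(|z|^3)$ at the origin. We have $|\nabla^j\lambda_\tau|\lesssim\tau^{-1}(t\varepsilon)^{-j}$ for $j=1,2$. By interpolation,
\[
\|\lambda_\tau\|_{C^s(|z|\le2)}\lesssim\tau^{-1}(t\varepsilon)^{-s}=\tau^{-s\eta}.
\]
Choose $\tau_k\ge2^k$ increasing so rapidly that $\lambda=\sum\lambda_{\tau_k}$ has small $C^s$ norm and
\[
\sum_{j\ne k}|\lambda_{\tau_j}|\le1/\tau_k\quad\text{on }\Delta_k=\{\max_i|z_i|\le\tau_k^{-1/2}\}.
\]
For $j<k$ this uses the vanishing at the origin, and for $j>k$ the bound on the norm. In the ball of radius $2$ define
\[
D=\{|z|^2+|w|^2+\lambda(z)<1\}.
\]
It is a small $C^s$ perturbation of the unit ball, and it is strictly pseudoconvex of class $C^s$. The fiber over $z$ is the disc of radius $R(z)=(1-|z|^2-\lambda(z))^{1/2}$. On $\Delta_k$, with $\tau=\tau_k$, we have $\lambda_\tau=O(\tau^{-1}\log\tau)$, and so
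\begin{equation}\label{radius}
R(z)^{-\tau}\approx e^{\tau\lambda_\tau(z)/2}\approx(|P(z/t)|+\varepsilon)^a .
\end{equation}

Let $\psi\in C_c^\infty(\C^m)$ equal $1$ near $(1,\dots,1)$ and $0$ near the other zeros of $P$. We take $\tau_1$ so large that each $\psi(z/t_k)$ is supported in the interior of $\Delta_k$. Put
\[
v=\sum_kk^{-2}t_k\,w^{\tau_k}\psi(z/t_k),\qquad f=\db v.
\]
The supports shrink to $\{z=0\}$ and $R(0)=1$, so $v$ is smooth on $D$. Since $|P|\gtrsim1$ on the support of $\db\psi$, (\ref{radius}) shows that the $k$-th term of $f$ is $O(k^{-2})$ on $\overline D$. Hence $f$ is continuous there.

Suppose $u$ is a solution in $C^\kappa(\overline D)$, or a bounded solution if $\kappa=0$. Then $u-v$ is holomorphic. Fix $k$ and write $\tau=\tau_k$. The coefficient of $w^\tau$ in $u$ has the form
\[
u_\tau(z)=k^{-2}t\,\psi(z/t)+h(z),
\]
with $h$ holomorphic near $\Delta_k$. The usual bound for Fourier coefficients and (\ref{radius}) give
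\begin{equation}\label{coef}
|u_\tau(z)|\lesssim\tau^{-\kappa}(|P(z/t)|+\varepsilon)^a\quad\text{on }\Delta_k.
\end{equation}
Consider the functional
\[
Lg=d^{-m}\sum_{P(x)=0}x_1\cdots x_m\,g(tx).
\]
By (\ref{coef}), $|Lu_\tau|\lesssim\tau^{-\kappa-ab}$. On monomials, $Lz^\nu=t^{|\nu|}$ if all $\nu_i\equiv-1\pmod d$, and $Lz^\nu=0$ otherwise. On the distinguished boundary of $\Delta_k$ we have $h=u_\tau=O(\tau^{\eta ad})$. Cauchy's estimates therefore give
\[
|Lh|\lesssim\tau^{\eta ad-\eta m(d-1)}\le\tau^{-1}.
\]
As $L(\psi(\cdot/t))=d^{-m}$, we conclude that
\[
k^{-2}\tau_k^{-1/2-\eta}\lesssim\tau_k^{-\kappa-ab}+\tau_k^{-1}.
\]
This is false for large $k$.
\end{proof}

We close with an elementary example showing that in Theorem \ref{main} the $r_j$ cannot be merely plurisubharmonic.

\begin{prop}\label{poly}
Let $p=z_1^4+z_2^4$. On the analytic polyhedron
\[
\Pi=\{z\in\C^2:|z_1|<1,\ |z_2|<1,\ |e^{p}|<1\}
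\]
there is a smooth, bounded, closed $(0,1)$-form with no bounded solution.
\end{prop}

\begin{proof}
Where $|z_2|<|z_1|/2$, put $x=z_2/z_1$ and $y=z_1(1+x^4)^{1/4}$. Then $y^4=p$, so on $\Pi$ the function $y$ takes values in four disjoint open sectors. Let $\theta\ge0$ be a nonzero radial test function on $|x|<1/4$. Set $f=y\,\theta(x)\,d\bar x$ where $|\arg y-\pi/4|<\pi/8$, and $f=0$ elsewhere in $\Pi$. This form is smooth and closed, and it is bounded because $|dx|\lesssim1/|z_1|$.

For small $c>0$, the smooth curve $X_c=\{p=-c^4,\ |z|\le1/2\}$ lies in $\Pi$. It carries the holomorphic form
\[
\sigma=z_1^{-3}dz_2=-z_2^{-3}dz_1=y^{-2}(1+x^4)^{-1/2}dx.
\]
A solution $u$ of $\db u=f$ is smooth. By Stokes' theorem and the mean value property,
\[
\Big|\int_{\partial X_c}u\,\sigma\Big|=\Big|\int_{X_c}f\wedge\sigma\Big|=\frac2c\int\theta\,dA .
\]
The cone $\{p=0\}$ is smooth along $|z|=1/2$ and transversal to that sphere, so $\int_{\partial X_c}|\sigma|$ stays bounded as $c\to0$. Hence $u$ is unbounded.
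\end{proof}

\end{document}
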